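\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\cE{\mathcal E}
\def\cW{\mathcal W}
\def\cA{\mathcal A}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cC{\mathcal C}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{Sobolev spaces and Brownian motion on random Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Sierpi\'nski carpets in $\R^d$ in which every cube chooses its holes independently of all other cubes. Let $p\in(1,\infty)$, and suppose that holes are rare or that successive scales are well separated. We prove that the $p$-conductance of the $n$-th pre-carpet has exact exponential order. Almost surely, the rescaled $p$-energies converge along a subsequence to an energy in whose domain the continuous functions are dense. For $p=2$ the limit is the Dirichlet form of a diffusion on the carpet with walk dimension larger than two.
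\end{abstract}

\section{Introduction}\label{sec1}

The Sobolev space $W^{1,p}(\R^d)$ and Brownian motion can both be recovered from the lattice $\mathbb Z^d$ by rescaling discrete energies. The same procedure makes sense on a fractal, but there the rescaling factor is not known beforehand. One has to show that conductances across annuli and reciprocals of Poincar\'e constants have the same order at all scales. Kigami \cite{Ki} called this property $p$-conductive homogeneity and built a Sobolev space $\cW^p(K)$ from it. Cao, Chen and Kumagai \cite{CCK} proved that, when it holds, $\cW^p(K)\subset C(K)$ precisely for $p$ above the Ahlfors regular conformal dimension $\dim_{AR}K$. The hard part of the theory is to obtain such a comparison of constants on a given infinitely ramified space. Here we obtain it, in the sense of moments, on carpets whose holes are placed independently in every cube. We then construct Sobolev spaces and diffusions on these carpets.

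\medskip

We recall what is known. Barlow and Bass \cite{BB1,BB2,BB3} constructed Brownian motion on generalized Sierpi\'nski carpets, and Kusuoka and Zhou \cite{KZ} gave an approach by Dirichlet forms. The $p$-energies on these carpets are due to Shimizu \cite{Sh}, Kigami \cite{Ki}, Murugan and Shimizu \cite{MS} and, for all carpets and all $p$, Murugan \cite{Mu}. Cao and Qiu \cite{CQ} treated carpets whose cells lie off the grid. All these proofs use that the cells of one level are congruent and symmetric.

On finitely ramified fractals the renormalization is finite dimensional, and randomness can be handled; see Hambly \cite{Ha} for random recursive gaskets. For carpets, the closest result is that of Hambly, Kumagai, Kusuoka and Zhou \cite{HKKZ}. Their pattern varies randomly with the level but is the same in all cells of one level, so that reflections are still available. For a random walk in a different multiscale environment, the planar Gaussian free field at high temperature, tightness was proved by Ding and Wang \cite{DW}. To our knowledge, no scaling limit has been constructed on a carpet with independent cells, in any dimension and for any $p$.

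The simplest case of our results is the following. Let $F_0=[0,1]^d$. To obtain $F_{n+1}$ from $F_n$, divide each of its cubes into $3^d$ equal cubes, and delete the central one with probability $\varepsilon$, independently of everything else. Put $K=\bigcap_nF_n$ and $\theta=1-3^{-d}\varepsilon$. Let $\mu$ be the weak limit of the measures $\theta^{-n}1_{F_n}dx$. Let $\cC_n$ be the least value of $\int_{F_n}|\nabla u|^p$ over functions $u$ that equal $0$ and $1$ on two given opposite faces of $[0,1]^d$.

\begin{theorem}\label{T:intro}
Let $d\ge2$, $p\in(1,\infty)$ and $s\geq1$. For every sufficiently small $\varepsilon>0$ there is a number $\tau\in(0,\theta)$ with the following properties.
\begin{enumerate}[\rm(i)]
\item $\sup_n\E\big[(\cC_n/\tau^n)^s+(\tau^n/\cC_n)^s\big]<\infty$.
\item Almost surely, a subsequence of the energies $\tau^{-n}\int_{F_n}|\nabla f|^p$ $\Gamma$-converges to an energy $\cE$ on $L^p(K,\mu)$ that vanishes only on constants. If $\cW^p$ is its domain, then $\cW^p\cap C(K)$ is dense both in $\cW^p$ and in $C(K)$.
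\item If $p=2$, then $(\cE,\cW^2)$ is a strongly local regular Dirichlet form, so it defines a diffusion on $K$. Its $k$-th positive eigenvalue is comparable to $k^{d_w/d_f}$, where $d_f=d+\log_3\theta$ and $d_w=2+\log_3(\theta/\tau)>2$.
\end{enumerate}
\end{theorem}

The general statements are Theorems \ref{T:moments} and \ref{T:limit}. They also allow every cube to have large holes of random shape and position, provided the contraction ratio is small. They include an analogue of the embedding theorem of \cite{CCK}, in which the threshold is no longer $\dim_{AR}K$.

The results have three limitations. They need a small parameter. The convergence is along a subsequence, which may depend on the realization, and we do not prove that the limit is unique. Finally, holes must stay away from the boundary of their parent cube, so Mandelbrot percolation is not covered.

Our method replaces reflection by stochastic homogenization, applied once at each scale. We borrow several ideas. The two dual subadditive quantities and the pigeonhole argument of Lemma \ref{L:contrast} come from Armstrong and Smart \cite{AS}, following Dal Maso and Modica \cite{DMM}. Homogenization is iterated over many scales in \cite{BO,ABK}, for non-degenerate equations. The constant $\chi$ below expresses the cutoff Sobolev inequality of \cite{BB4}. Eriksson-Bique \cite{EB} showed that harmonic functions can serve as cutoff functions in that inequality. Independence of disjoint annuli is used as in \cite{GM}. The new point is a set of three constants of a cell, defined through its boundary alone, whose moments are reset to a universal size by homogenization.

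\section{Settings}\label{sec2}

Throughout, $d\ge2$, $Q=[0,1]^d$, $p\in(1,\infty)$ and $p'=p/(p-1)$. We also fix the exponents
\[
q=4dpp',\qquad \frac1{p_-}=\frac1p+\frac1q,\qquad \frac1{p_+}=\frac1p-\frac1q .
\]
Note that $d/q\le\min\{1/16,1/(4p')\}$. Hence $W^{1,p_-}(Q)$ embeds compactly in $L^{p_+}(Q)$, and its trace map into $L^p(\partial Q)$ is compact.

\begin{definition}
A \emph{pattern} of side $N$ is a set $S\subset\{0,\dots,N-1\}^d$ with the following properties.
\begin{enumerate}[(S1)]
\item $S$ contains every site that has a coordinate equal to $0$ or $N-1$.
\item $S$ is connected in the nearest neighbor graph.
\item The intersection of $S$ with any box $I_1\times\dots\times I_d$, where each $I_i$ consists of one integer or of two consecutive integers, is connected or empty.
\end{enumerate}
The pattern is \emph{full} if it contains all $N^d$ sites. The set $N^{-1}(S+Q)$ is called a \emph{block} of side $N$. Given blocks $G_z$, $z\in S$, of a common side, put
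\[
S\circ(G_z)=N^{-1}\bigcup_{z\in S}(z+G_z).
\]
\end{definition}

Condition (S3) is the non-diagonality condition of Barlow and Bass. The set $S\circ(G_z)$ is again a block. Indeed, a box as in (S3) that straddles several of the $G_z$ contains only boundary sites of these, so (S3) for such a box follows from (S1) for the $G_z$ and (S3) for $S$.

\begin{definition}
Let $\mathbf S$ be a random pattern of side $L$. Attach an independent copy of $\mathbf S$ to every $L$-adic cube in $Q$. A cube of side $L^{-j}$ is said to have \emph{generation} $j$. Put $F_0=Q$. Obtain $F_{j+1}$ from $F_j$ by replacing each of its cubes of generation $j$ with the scaled block of the attached pattern. The cubes that make up $F_j$ are called \emph{retained}. The \emph{random carpet} is $K=\bigcap_nF_n$.
\end{definition}

Put $\theta=\E|F_1|$ and $\mu_n=\theta^{-n}1_{F_n}dx$. The $\mu_n$-mass of each $L$-adic cube is eventually a martingale, so almost surely $\mu_n$ converges weakly to a measure $\mu$. This measure has support $K$ and no atoms; see Section \ref{sec4}. The Hausdorff dimension of $K$ is $d_f=d+\log_L\theta$ \cite{MW}.

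\begin{assumption}\label{A}
The integers $\ell\ge3$, $r\geq1$ and the number $\delta\ge0$ are such that:
\begin{enumerate}[(i)]
\item $L=\ell^r$, $\theta<1$, and the law of $\mathbf S$ is invariant under the isometries of $Q$;
\item with probability at least $1-\delta$ the pattern $\mathbf S$ is \emph{coarse}, which means that its block is also a block of side $\ell$.
\end{enumerate}
\end{assumption}

Only the law of $\mathbf S$ is symmetric, not the patterns themselves. For example, with $\delta=0$, every cube may lose one interior subcube of relative size $1/\ell$, chosen uniformly.

For a block $F$, let $W(F)$ be the space $W^{1,p}$ of the interior of $F$. By (S1), each $f\in W(F)$ has a trace on all of $\partial Q$. Let $\langle f\rangle$ be the mean of this trace, and put $Df=\int_{\partial Q}f\,\mathbf n$, where $\mathbf n$ is the outer normal. Thus $D_if$ is the difference of the means of $f$ on two opposite faces.

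\begin{definition}
Let $U_i\in W(F)$ minimize $\|\nabla u\|_p$ among the functions with trace $x_i$ on $\partial Q$. We call $U=(U_1,\dots,U_d)$ the \emph{coordinates} of $F$. By truncation, $U$ takes values in $Q$. Put $g=\sum_i|\nabla U_i|$ and $\kappa(F)=\|g\|_p$. Let $\lambda(F)$ and $\chi(F)$ be the best constants in
\[
\|f-\langle f\rangle\|_{L^p(\partial Q)}\le\lambda\|\nabla f\|_p,\qquad
\|(f-\langle f\rangle)g\|_p\le\chi\|\nabla f\|_p\qquad(f\in W(F)).
\]
For $b>0$ define
\[
\Lambda(F,b)=\max\big\{1,\ \kappa(F)/b,\ b\lambda(F),\ \chi(F)^{1/2}\big\}.
\]
\end{definition}

The numbers $\kappa^p$ and $\lambda^p$ play the roles of Kigami's conductance and neighbor disparity constants. We shall also use
\[
\nu_i(F)=\|\nabla U_i\|_p^p,\qquad \rho_i(F)=\sup\{|D_if|^{p'}:\|\nabla f\|_p\le1\}.
\]
Since $D_iU_i=1$, we have
\begin{equation}\label{e:basic}
(2\lambda)^{-p}\le\rho_i^{1-p}\le\nu_i\le\kappa^p,\qquad \kappa\le\sum_i\nu_i^{1/p}.
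\end{equation}

Our first main result is conductive homogeneity in the sense of moments.

\begin{theorem}\label{T:moments}
Let $\ell\ge3$ and $s\ge4q$. There is $r_0\geq3$, and for each $r\ge r_0$ there is $\delta>0$, such that Assumption \ref{A} implies the following. There is $\tau\in[L^{-1/32},\theta)$ with
\begin{equation}\label{e:main}
\sup_{n\geq0}\E\big[\Lambda(F_n,\tau^{n/p})^s\big]<\infty .
\end{equation}
If $\mathbf S$ is almost surely coarse, then \eqref{e:main} holds for every exponent in place of $s$.
\end{theorem}

Put $\cE_n(f)=\tau^{-n}\int_{F_n}|\nabla f|^p$ for $f\in W(F_n)$. Since $\mu$ has no atoms, there are Borel maps $\pi_n:K\to F_n$ that carry $\mu$ to a multiple of $\mu_n$ and converge to the identity in measure. We identify $f$ with $f\circ\pi_n$. In this way $\cE_n$ becomes a functional on $L^p(K,\mu)$, equal to $+\infty$ off $W(F_n)$.

\begin{theorem}\label{T:limit}
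In the situation of Theorem \ref{T:moments}, almost surely a subsequence of $\cE_n$ $\Gamma$-converges to a functional $\cE$ with the following properties. Let $\cW^p=\{\cE<\infty\}$, with norm $\|f\|_{L^p(\mu)}+\cE(f)^{1/p}$.
\begin{enumerate}[\rm(i)]
\item $\cE^{1/p}$ is a lower semicontinuous seminorm that vanishes exactly on the constants. It satisfies Clarkson's inequalities and is not increased by composition with $1$-Lipschitz functions. The embedding of $\cW^p$ in $L^p(K,\mu)$ is compact.
\item $\cW^p\cap C(K)$ is dense in $\cW^p$ and in $C(K)$.
\item Let $\sigma=L^{p-d}/\tau$. If $\sigma\le1$, then $\cW^p$ contains an unbounded function. If $\sigma>1$ and $\mathbf S$ is almost surely coarse, then $\cW^p\subset C(K)$.
\item If $p=2$, then $(\cE,\cW^2)$ is a conservative, irreducible, strongly local regular Dirichlet form on $L^2(K,\mu)$. Its $k$-th positive eigenvalue lies between two constant multiples of $k^{d_w/d_f}$, where $d_w=2+\log_L(\theta/\tau)>2$. The constants may depend on the realization.
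\end{enumerate}
\end{theorem}

For $p=2$, the form $\cE_n$ on $L^2(\mu_n)$ belongs to reflecting Brownian motion on $F_n$ with generator $(\theta/\tau)^n\Delta$. The proof gives asymptotic compactness as well as $\Gamma$-convergence. Hence the semigroups of these processes converge along the subsequence \cite{KS}, and the limit is the semigroup of a diffusion on $K$ \cite[Theorem 7.2.2]{FOT}.

\begin{proof}[Proof of Theorem \ref{T:intro}]
Take $\ell=3$, the exponent $\max\{ps,4q\}$, and $r=r_0$. Regard $r$ generations of the construction as one. The resulting pattern is full, and hence coarse, with probability at least $1-3^{rd}\varepsilon$. So Theorems \ref{T:moments} and \ref{T:limit} apply for small $\varepsilon$, and we replace their $\tau$ by $\tau^{1/r}$. Lemma \ref{L:crude} below extends \eqref{e:main} from multiples of $r$ to all $n$. Part (i) follows from \eqref{e:basic} and $\rho_1^{1-p}\le\cC_n\le\nu_1$.
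\end{proof}

\begin{remark}
Suppose that $\mathbf S$ is full with positive probability. Then almost surely, for every $n$, some retained cube and its neighbors acquire no hole for $n$ generations. The conductances there have the Euclidean order $L^{n(d-p)}$, while typical ones have order $\sigma^{-n}=L^{n(d-p)}\tau^n$. So the bounds that characterize conductive homogeneity, which are uniform over all cells, do not hold.

For the same reason $K$ has a weak tangent that contains a cube, and therefore $\dim_{AR}K\ge d$ \cite[Section 6.1]{MT}. On the other hand $\sigma=1/\tau>1$ when $p=d$. If $\mathbf S$ is almost surely coarse, we conclude that $\cW^d\subset C(K)$ although $d\le\dim_{AR}K$. Thus, for the spaces constructed here, the criterion $\sigma>1$ of \cite{CCK} remains valid but its geometric form $p>\dim_{AR}K$ does not.
\end{remark}

\section{Proof of Theorem \ref{T:moments}}\label{sec3}

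We begin with the idea. For a coarse pattern, $F_{n+1}$ is made from $F_n$ in two operations. Independent copies of $F_n$ are placed side by side in large arrays, and then holes are cut. The second operation multiplies $\Lambda$ by a bounded factor, which over $n$ generations would give an exponential loss. The first operation repairs this loss. A large array homogenizes, so it resembles a solid cube with a new conductivity. Its constant $\Lambda$ therefore returns to a universal size, however large it was before. We have to prove this using nothing about $F_n$ except the symmetry of its law and a moment bound for $\Lambda$.

In this section $C$ depends only on $d$ and $p$ unless stated otherwise. Let $G=S\circ(G_z)$, where $S$ has side $N$. Write $R_z=N^{-1}(z+Q)$, and write $\kappa_z,\lambda_z,\chi_z$ for the constants of $G_z$. Define
\[
V(x)=N^{-1}\big(z+U^{G_z}(Nx-z)\big)\quad\text{on }G\cap R_z,\qquad g_V=\sum_i|\nabla V_i|,
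\]
where $U^{G_z}$ denotes the coordinates of $G_z$. The map $V$ sends $G\cap R_z$ into $R_z$, and its trace on $\partial R_z$ is the identity. Hence $V\in W(G)^d$.

For $f\in W(G)$ put $E_z=\|\nabla f\|_{L^p(G\cap R_z)}$ and $f_z(y)=Nf((y+z)/N)$. Let $\bar f$ be the step function whose value on $R_z$ is the mean of $f$ over $\partial R_z$. Scaling gives
\begin{equation}\label{e:cell}
\begin{gathered}
\|f-\bar f\|_{L^p(\partial R_z)}\le N^{-1/p'}\lambda_zE_z,\qquad
\|g_V\|_{L^p(G\cap R_z)}=N^{-d/p}\kappa_z,\\
\|(f-\bar f)g_V\|_{L^p(G\cap R_z)}\le N^{-1}\chi_zE_z .
\end{gathered}
\end{equation}
If $R_z$ and $R_y$ share a face, we can compare both values of $\bar f$ with the mean of $f$ on that face. This gives
\begin{equation}\label{e:adj}
|\bar f(R_z)-\bar f(R_y)|\le N^{d/p-1}(\lambda_zE_z+\lambda_yE_y).
\end{equation}
Let $\hat f$ be the continuous function that is multilinear on each $R_z$, $z\in S$, and whose value at a vertex is the average of $\bar f$ over the cubes of $S$ containing that vertex. Let $h$ be the step function with values
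\[
h_z=N^{d/p}\sum_{y\in S,\ |y-z|_\infty\le1}\lambda_yE_y .
\]
By (S3), \eqref{e:cell} and \eqref{e:adj},
\begin{equation}\label{e:interp}
|\nabla\hat f|+N|\hat f-\bar f|\le Ch,\qquad
\|f-\hat f\|_{L^p(\partial R_z)}\le CN^{-1-(d-1)/p}h_z .
\end{equation}

\begin{lemma}\label{L:crude}
Let $g$ belong to the coordinates $U$ of $G$. For $f\in W(G)$,
\begin{equation}\label{e:cacc}
\|fg\|_p\le d\|fg_V\|_p+dp\|\nabla f\|_p .
\end{equation}
There is a constant $C_N$, depending only on $N,d,p$, such that
\[
|\bar f-\langle f\rangle|\le C_N\max_z\lambda_z\,\|\nabla f\|_p,\qquad
\Lambda(G,b)\le C_N\max_z\Lambda(G_z,b).
\]
\end{lemma}

\begin{proof}
By truncation we may assume that $f$ is bounded. The function $U_i-V_i$ has zero trace and is bounded by $1$. Test the Euler--Lagrange equation of $U_i$ with $(U_i-V_i)|f|^p$. H\"older's inequality gives
\[
\|f\nabla U_i\|_p^p\le\|f\nabla U_i\|_p^{p-1}\big(\|f\nabla V_i\|_p+p\|\nabla f\|_p\big),
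\]
and \eqref{e:cacc} follows. Taking every $G_z=Q$ shows in particular that $\chi$ is finite for all blocks.

The bound for $\bar f-\langle f\rangle$, and $\lambda(G)\le C_N\max\lambda_z$, follow from (S2), \eqref{e:adj} and \eqref{e:cell}. Since $V_i$ competes with $U_i$, we have $\kappa(G)\le d\max\kappa_z$. Finally \eqref{e:cacc} and \eqref{e:cell} give $\chi(G)\le C_N(1+\max\chi_z+\max\kappa_z\max\lambda_z)$.
\end{proof}

For full patterns we need bounds that do not deteriorate with $N$. Write $\avg$ for the average over $z$, and $[Y]=(\avg Y_z^q)^{1/q}$. Note that $\max Y_z\le N^{d/q}[Y]$. Suppose that $M$ divides $N$, and divide $Q$ into $M^d$ equal cubes $R$. Let $D_{(M)}f$ be the step function whose value on $R$ is
\begin{equation}\label{e:DM}
|R|^{-1}\int_{\partial R}f\,\mathbf n=\avg_{R_z\subset R}Df_z .
\end{equation}

\begin{lemma}\label{L:array}
Suppose that $S$ is full.
\begin{enumerate}[\rm(i)]
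\item $\nu_i(G)\le\avg\nu_i(G_z)$ and $\rho_i(G)\le\avg\rho_i(G_z)$.
\item $\|(f-\bar f)g_V\|_p\le N^{-1/2}[\sqrt\chi]^2\|\nabla f\|_p$. Also $\|\varphi g_V\|_p\le[\kappa]\,\|\varphi\|_{L^{p_+}(Q)}$ for every $\varphi$ that is constant on each $R_z$.
\item $\lambda(G)\le C[\lambda]$ and $\chi(G)\le C(1+N^{-1/2}[\sqrt\chi]^2+[\kappa][\lambda])$. In particular $\Lambda(G,b)\le C[\Lambda(\cdot,b)]$.
\item For each $\eta>0$ there are $N_0$ and a power $M$ of $\ell$ with the following property. If $N\ge N_0$ is a multiple of $M$, then for all $f\in W(G)$ and $\xi\in\R^d$ there is $c\in\R$ with
\begin{multline*}
\|f-\xi\cdot x-c\|_{L^p(\partial Q)}+\|\bar f-\xi\cdot x-c\|_{L^{p_+}(Q)}\\
\le C\|D_{(M)}f-\xi\|_{L^p(Q)}+\eta\big([\lambda]\|\nabla f\|_p+|\xi|\big).
\end{multline*}
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use the competitor $V_i$, and apply H\"older's inequality to $D_if=\avg D_if_z$. Part (ii) follows from \eqref{e:cell} and H\"older's inequality.

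H\"older's inequality also gives $\|h\|_{p_-}\le C[\lambda]\|\nabla f\|_p$. As $h$ is a step function, $\|h\|_p\le N^{d/q}\|h\|_{p_-}$ and $\|h\|_{p_+}\le N^{2d/q}\|h\|_{p_-}$. With $\Sigma=\bigcup_z\partial R_z$, \eqref{e:interp} therefore yields
\begin{equation}\label{e:hat}
\|\nabla\hat f\|_{p_-}+N^{1/(2p')}\big(\|\hat f-\bar f\|_{p_+}+\|f-\hat f\|_{L^p(\Sigma)}\big)\le C[\lambda]\|\nabla f\|_p .
\end{equation}
For $\varphi\in W^{1,p_-}(Q)$ with mean $c$ over $Q$, put
\[
\Theta(\varphi)=\|\varphi-c\|_{L^p(\partial Q)}+\|\varphi-c\|_{L^{p_+}(Q)} .
\]
Then $\Theta(\varphi)\le C_0\|\nabla\varphi\|_{p_-}$ with $C_0=C_0(d,p)$. Applying this to $\hat f$ gives
\[
\|f-\langle f\rangle\|_{L^p(\partial Q)}+\|\bar f-\langle f\rangle\|_{p_+}\le C[\lambda]\|\nabla f\|_p .
\]
Together with (ii) and \eqref{e:cacc}, this proves (iii).

We claim that for each $\eta>0$ and all large $M$,
\begin{equation}\label{e:ehr}
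\Theta(\varphi)\le C_0\|D_{(M)}\varphi\|_p+\eta\|\nabla\varphi\|_{p_-}.
\end{equation}
Otherwise there are counterexamples $\varphi_j$ with mean zero, $\|\nabla\varphi_j\|_{p_-}=1$ and $M_j\to\infty$. We may assume that they converge weakly to some $\varphi$. Then $\Theta(\varphi_j)\to\Theta(\varphi)$ by compactness. The functions $D_{(M_j)}\varphi_j$ are local averages of $\nabla\varphi_j$, so they converge weakly to $\nabla\varphi$. We obtain $\Theta(\varphi)\ge C_0\|\nabla\varphi\|_{p_-}+\eta$, a contradiction.

Apply \eqref{e:ehr} to $\hat f-\xi\cdot x$. By \eqref{e:hat}, replacing $\hat f$ with $f$ or $\bar f$ in the resulting inequality costs at most $C(M)N^{-1/(2p')}[\lambda]\|\nabla f\|_p$. This proves (iv).
\end{proof}

A random block $F$ of fixed side is called \emph{$(b,B)$-regular} if its law is invariant under the isometries of $Q$ and $\|\Lambda(F,b)\|_{L^s(\P)}\le B$. Let $F^{[N]}$ be the full array of $N^d$ independent copies of $F$. The inequalities above are unchanged when all energies are multiplied by $b^{-p}$, so in proofs we may take $b=1$. Put
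\[
\bar\nu(N)=\E\nu_i(F^{[N]}),\qquad\bar\rho(N)=\E\rho_i(F^{[N]}).
\]
These do not depend on $i$, and they decrease along the powers of $\ell$. By \eqref{e:basic} and Jensen's inequality,
\begin{equation}\label{e:range}
(b/2B)^p\le\bar\rho(N)^{1-p}\le\bar\nu(N)\le(Bb)^p .
\end{equation}

\begin{lemma}\label{L:contrast}
For every $B$ there is $M_*$ such that, for every $(b,B)$-regular $F$, some power $m\le M_*$ of $\ell$ satisfies $\bar\nu(m)\bar\rho(m)^{p-1}\le2$.
\end{lemma}

\begin{proof}
Suppose not. Then for each $j$ there is a $(1,B)$-regular block $F$ for which the inequality fails at all powers $m\le\ell^{j^2}$. We suppress $j$ in the notation, and take limits as $j\to\infty$. Put $N=\ell^j$. By \eqref{e:range} and the pigeonhole principle, there is $k\in\{1,N,\dots,N^{j-1}\}$ with
\[
\bar\rho(k)-\bar\rho(kN)\to0 .
\]
Put $G=F^{[kN]}$ and $\xi=\bar\rho(k)e_1$.

On any block the concave functional $\Psi(f)=pD_1f-\|\nabla f\|_p^p$ has maximum $(p-1)\rho_1$. The maximizer is unique up to constants and satisfies $D_1f=\|\nabla f\|_p^p=\rho_1$. Let $f$ be the maximizer for $G$. We first show that $f$ is macroscopically affine, in the sense that for each fixed power $M$ of $\ell$,
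\begin{equation}\label{e:flat}
\|D_{(M)}f-\xi\|_p\to0\quad\text{in probability}.
\end{equation}

View $G$ as an array of $N^d$ independent copies $G_z$ of $F^{[k]}$, and let $u_z$ be the maximizer for $G_z$. Since $\Psi(f)=\avg\Psi(f_z)$,
\[
\E\avg\big(\Psi(u_z)-\Psi(f_z)\big)=(p-1)\big(\bar\rho(k)-\bar\rho(kN)\big)\to0 .
\]
We also have $\Psi((u_z+f_z)/2)\le\Psi(u_z)$, and both $\E\avg\|\nabla u_z\|_p^p$ and $\E\avg\|\nabla f_z\|_p^p$ are bounded. Uniform convexity of $L^p$, on the product of the probability space with the disjoint union of the $G_z$, now gives $\E\avg\|\nabla(f_z-u_z)\|_p^p\to0$. By the definition of $\rho_i$ and H\"older's inequality, $\E\avg|Df_z-Du_z|\to0$.

The vectors $Du_z$ are independent and identically distributed. Their second moments are bounded, because $|Du_z|\le\sum_i\rho_i^{1/p'}\rho_1^{1/p}$. Their mean is $\xi$, because for $i\ne1$ the reflection $x_i\mapsto1-x_i$ preserves $\Psi$ and the law of $G_z$ but reverses $D_i$. So \eqref{e:flat} follows from \eqref{e:DM} and Chebyshev's inequality.

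Next we give $f$ affine boundary values. From now on view $G$ as an array of $(kN)^d$ copies of $F$, and let $V$, $\bar f$ and $[\,\cdot\,]$ refer to this array. Put $A=[\Lambda(\cdot,1)]$. Then $\|A\|_{L^s}\le B$ and $\rho_i(G)\le(2A)^{p'}$. Fix small $\omega,\eta>0$, and take $M$ and $c$ from Lemma \ref{L:array}(iv). Put $\psi(y)=\min\{1,\operatorname{dist}(y,\partial Q)/\omega\}$ and
\[
u=\xi\cdot V+\psi(V)\,(f-c-\xi\cdot V).
\]
The trace of $u$ is $\xi\cdot x$. Hence
\[
|\xi|\,\nu_1(G)^{1/p}\le\|\nabla u\|_p\le\rho_1(G)^{1/p}+|\xi|\,\|1_{\{\psi(V)<1\}}g_V\|_p+\omega^{-1}\|(f-c-\xi\cdot V)g_V\|_p .
\]
By Lemma \ref{L:array}(ii), the second term is at most $C|\xi|A(\omega+N^{-1})^{1/p_+}$. Write $f=(f-\bar f)+\bar f$ in the third term, and use $|V-x|\le C/N$ and parts (ii) and (iv) of that lemma. The third term is then at most
\[
C(B)\,\omega^{-1}\Big(A\|D_{(M)}f-\xi\|_p+(\eta+N^{-1/2})A^{2+p'}\Big).
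\]
Moreover $A\|D_{(M)}f-\xi\|_p\le C(B,M)A^{2+p'}$, and $A^{2+p'}$ is bounded in $L^{2p}(\P)$ since $s\ge4q$. So by \eqref{e:flat} this quantity tends to $0$ in $L^p(\P)$.

Take $L^p(\P)$ norms, and let $j\to\infty$, then $\eta\to0$, then $\omega\to0$. We find
\[
\bar\rho(k)\,\bar\nu(kN)^{1/p}\le\bar\rho(kN)^{1/p}+o(1).
\]
Since $\bar\rho(k)\ge\bar\rho(kN)\ge B^{-p'}$, this gives $\bar\nu(kN)\bar\rho(kN)^{p-1}\le1+o(1)$, a contradiction.
\end{proof}

\begin{proposition}\label{P:reset}
There is $B_0=B_0(d,p)$ with the following property. For every $B$ there is $M_0$ such that, if $F$ is $(b,B)$-regular and $m\ge M_0$ is a power of $\ell$, then $F^{[m]}$ is $(b',B_0)$-regular for some $b'\in[b/2B,\,Bb]$.
\end{proposition}

\begin{proof}
Let $m_1\le M_*$ be given by Lemma \ref{L:contrast}. Put $G=F^{[m_1]}$ and $b'=\bar\nu(m_1)^{1/p}$. By \eqref{e:range}, $b'$ lies in the stated range. By Lemma \ref{L:array}(iii), $G$ is $(b',B_1)$-regular with $B_1=CB^2$. Normalize so that $b'=1$. Then $\E\nu_i(G)=1$ and $\E\rho_i(G)\le2^{1/(p-1)}$.

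Take $\eta=1/B_1$ and $\xi=0$ in Lemma \ref{L:array}(iv). Apply H\"older's inequality to \eqref{e:DM}. For large powers $N$ of $\ell$ we obtain
\begin{align*}
\kappa(G^{[N]})&\le\sum_i\big(\avg\nu_i(G_z)\big)^{1/p},\\
\lambda(G^{[N]})&\le C\max_{i,R}\Big(\avg_{R_z\subset R}\rho_i(G_z)\Big)^{1/p'}+C[\lambda]/B_1,
\end{align*}
where $R$ runs over $M^d$ cubes and $M$ depends only on $B$. By the Marcinkiewicz--Zygmund inequality, the averages of $\nu_i$ and $\rho_i$ converge to their expectations in $L^{s/p}(\P)$ and $L^{s/p'}(\P)$ respectively. The rate does not depend on $F$. Hence there is a power $N_1=N_1(B)$ of $\ell$ such that
\begin{equation}\label{e:univ}
\|\kappa(G^{[N]})\|_{L^s}+\|\lambda(G^{[N]})\|_{L^s}\le C\qquad\text{for all powers }N\ge N_1 .
\end{equation}

It remains to reset $\chi$. The block $G'=G^{[N_1]}$ is $(1,CB_1)$-regular and satisfies \eqref{e:univ}. Apply Lemma \ref{L:array}(iii) to an array of copies of $G'$. It gives
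\[
\big\|\chi(G^{[N_1N]})^{1/2}\big\|_{L^s}\le C(1+N^{-1/4}B_1),
\]
which is at most $2C$ for large $N$. Since $F^{[m]}=G^{[m/m_1]}$ and $m_1\le M_*$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:moments}]
\emph{Step 1: the induction.} Let $C_\ell$ be the constant of Lemma \ref{L:crude}. Put $B=\max\{\Lambda(Q,1),\,2C_\ell\ell^dB_0\}$. Choose $r_0\ge3$ so that $\ell^{r_0-1}\ge M_0(B)$ and $\ell^{r_0/32}\ge(2B)^p$. We show that each $F_n$ is $(b_n,B)$-regular, where $b_0=1$ and $b_n/2B\le b_{n+1}\le Bb_n$.

We have $F_{n+1}=\mathbf S\circ(G_z)$, where the $G_z$ are $L^d$ independent copies of $F_n$, independent of $\mathbf S$. Let $b_{n+1}$ be the number $b'$ given by Proposition \ref{P:reset} for $F_n$ and $m=\ell^{r-1}$. If $\mathbf S$ is coarse, then $F_{n+1}$ is obtained by inserting copies of $F_n^{[m]}$ in a pattern of side $\ell$. If it is not, we apply Lemma \ref{L:crude} with $N=L$. Therefore
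\[
\|\Lambda(F_{n+1},b_{n+1})\|_{L^s}\le C_\ell\ell^dB_0+\delta^{1/s}\,C_L\cdot2B\cdot L^dB .
\]
This is at most $B$ if $\delta$ is small enough.

\smallskip
\emph{Step 2: exact exponential order.} We adapt the resistance estimate of \cite{BB2}. Constants may now depend on $B$ and $L$. By \eqref{e:range},
\[
a_n:=\E\nu_1(F_n)\asymp b_n^p,\qquad \E\rho_1(F_n)\asymp b_n^{-p'} .
\]
Write $F_{n+m}=S\circ(G_z)$, where $S$ is the pattern of $F_m$, of side $N=L^m$, and the $G_z$ are independent copies of $F_n$.

For the upper bound, let $U_1$ be the first coordinate of $F_m$. Form $\hat U_1$ using $F_m=S\circ(Q)$, and change its values at the vertices on $\partial Q$ to $x_1$. Call the resulting piecewise multilinear function $\varphi$. It equals $x_1$ on $\partial Q$. By \eqref{e:interp},
\[
\|\nabla\varphi\|_{L^p(F_m)}^p\le C\big(\nu_1(F_m)+N^{-1}\big).
\]
Since $F_m$ contains the slab $Q\cap\{x_2\le N^{-1}\}$, we have $\nu_1(F_m)\ge N^{-1}$. The function $\varphi(V)$ competes for $\nu_1(F_{n+m})$, so
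\[
\nu_1(F_{n+m})\le C\sum_{z\in S}\kappa_z^p\int_{R_z}|\nabla\varphi|^p .
\]
Conditioning on $F_m$ and taking expectations gives $b_{n+m}\le Cb_nb_m$.

For the lower bound, the Hahn--Banach theorem gives a vector field $J$ on $F_m$ with $\|J\|_{p'}^{p'}=\rho_1(F_m)$ and $D_1\varphi=\int J\cdot\nabla\varphi$ for all $\varphi\in W(F_m)$. Put $J_z=\|J\|_{L^{p'}(R_z)}+N^{-d/p'}$. As $\rho_1(F_m)\ge1$, we have $\sum J_z^{p'}\le C\rho_1(F_m)$. For $f\in W(F_{n+m})$, \eqref{e:interp} gives
\[
|D_1f|\le|D_1\hat f|+|D_1(f-\hat f)|\le C\sum_{z\in S}J_z\sum_{|y-z|_\infty\le1}\lambda_yE_y .
\]
By H\"older's inequality, $\rho_1(F_{n+m})\le C\sum_zJ_z^{p'}\sum_{|y-z|_\infty\le1}\lambda_y^{p'}$. Taking expectations gives $b_{n+m}\ge C^{-1}b_nb_m$.

By Fekete's lemma, $b_n\asymp\tau^{n/p}$ for some $\tau\ge(2B)^{-p}\ge L^{-1/32}$. This proves \eqref{e:main}.

\smallskip
\emph{Step 3: $\tau<\theta$.} Let $U$ be the coordinates of $F_n$. For every multilinear function $\varphi$ on $Q$,
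\begin{equation}\label{e:firstvar}
\E\int_{F_n}|\nabla U_1|^{p-2}\nabla U_1\cdot\nabla(\varphi(U))=a_n\int_Q\partial_1\varphi .
\end{equation}
Indeed, expand $\varphi$ in the monomials $\prod_{i\in I}(x_i-\frac12)$. If $I$ contains some $i\ne1$, both sides vanish by reflection in $x_i$. The cases $I=\emptyset$ and $I=\{1\}$ are clear.

Now let $\varphi$ be multilinear on each cube of generation one, with value $0$ at the vertices on $\partial Q$ and value $x_1$ at the other vertices. By (S1), $\partial_1\varphi=1$ on $Q\setminus F_1$. Hence $\int_{F_1}\partial_1\varphi=-(1-|F_1|)$. Use the competitor $V_1+t\varphi(V)$ on $F_{n+1}=\mathbf S\circ(G_z)$, together with
\[
|X+tY|^p\le|X|^p+pt|X|^{p-2}X\cdot Y+Ct^{p\wedge2}(|X|^p+|Y|^p),\qquad 0\le t\le1 .
\]
Applying \eqref{e:firstvar} in each cube gives $a_{n+1}\le\big(\theta-pt(1-\theta)+Ct^{p\wedge2}\big)a_n$. Taking $t$ small shows that $\tau<\theta$.

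\smallskip
\emph{Step 4: all moments.} Suppose that $\mathbf S$ is almost surely coarse, and put $X_n=\Lambda(F_n,b_n)^q$. By Lemmas \ref{L:crude} and \ref{L:array}(iii), $X_{n+1}$ is at most $C'$ times the average of $L^d$ independent copies of $X_n$. The constant $C'$ does not depend on $r$. Increase $r_0$ so that $L^{d/2}\ge2C'$, and expand the $k$-th power of the average, where $k\ge2$. We find that $\E X_{n+1}^k$ is at most $2^{-k}\E X_n^k$ plus a polynomial in the lower moments of $X_n$. Induction on $k$ shows that $\sup_n\E X_n^k<\infty$.
\end{proof}

\section{Proof of Theorem \ref{T:limit}}\label{sec4}

The constants $\Lambda$ of the individual cubes need not be bounded, so the usual regularity theory does not apply. We shall use two substitutes. Inside a typical cube, the constants grow only slowly with the depth. Around every point, at least half of the scales are typical. In this section constants may depend on the law of $\mathbf S$.

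The sequence $W_n=|F_n|/\theta^n$ is the martingale of a Galton--Watson process with bounded offspring. So it is bounded in every $L^k(\P)$, and $\P(W_n\ge1/2)\ge c>0$. By (S1), $W_{n+i}$ is at least $L^{-di}$ times the maximum of $2^i$ independent copies of $W_n$. Also $W_n\ge L^{-dn}$. Therefore $\P(W_n<L^{-di}/2)\le(1-c)^{2^i}$ for all $n$ and $i$, and $1/W_n$ is bounded in every $L^k(\P)$ too. In particular, almost surely every retained cube has positive $\mu$-measure.

Let $R$ be any cube of generation $j\le n$, retained or not. Let $F^R$ be the block obtained by running the construction inside $R$ up to generation $n$, and rescaling $R$ to $Q$. For $i\ge0$ write $F^R=S\circ(G_z)$ with $S$ of side $L^i$. If $i\ge n-j$, every $G_z$ equals $Q$. Define
\[
T_{n,R}=\sup_{i\ge0}\ L^{-i/16}\max_{z\in S}\ \max\Big\{\Lambda\big(G_z,\tau^{(n-j)/p}\big),\ \frac{|G_z|}{\theta^{n-j}},\ \frac{\theta^{n-j}}{|G_z|}\Big\}.
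\]
This variable depends only on the patterns attached to $R$ and its subcubes. Since $L^{-1/32}\le\tau<\theta<1$ and $s>32d$, Theorem \ref{T:moments} gives
\begin{equation}\label{e:T}
\E T_{n,R}^s\le C\sum_{i\ge0}L^{id-is/32}\le C .
\end{equation}

When we work \emph{at generation $j$}, we dilate by $L^j$ so that cubes of that generation have side one. We then take integrals of gradients with respect to $\tau^{j-n}dx$, and integrals of functions with respect to $\theta^{j-n}dx$. The corresponding norms are written $\|\nabla f\|$ and $\|f\|_k$. Products such as $fg_V$ count as gradients. Let $\bar f_i$, $V^i$ and $g_i$ denote $\bar f$, $V$ and $g_V$ for the decomposition of side $L^i$.

\begin{lemma}\label{L:temp}
Let $T=T_{n,R}$, $f\in W(F^R)$ and $i\ge0$. At generation $j$,
\begin{align}
\|f-\bar f_i\|_{p_+}&\le CT^2L^{-i/2}\|\nabla f\|,\label{e:sob}\\
\|fg_i\|&\le CT^5\big(L^{-i/4}\|\nabla f\|+L^i\|f\|_p\big).\label{e:cs}
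\end{align}
\end{lemma}

\begin{proof}
A cube $R'$ of depth $i$ has measure at most $TL^{i/16-id}$. By Lemma \ref{L:crude}, on such a cube
\[
|\bar f_{i+1}-\bar f_i|\le CTL^{i/16}L^{i(d/p-1)}\|1_{R'}\nabla f\| .
\]
Sum the $p_+$-th powers over $R'$ and use $p_+>p$. This gives
\[
\|\bar f_{i+1}-\bar f_i\|_{p_+}\le CT^2L^{i(1/8+d/q-1)}\|\nabla f\| .
\]
Since $\bar f_i\to f$ in $L^p$, \eqref{e:sob} follows.

By \eqref{e:cell}, $\|(f-\bar f_i)g_i\|\le T^2L^{-7i/8}\|\nabla f\|$ and $\|\bar f_ig_i\|\le T^2L^{i/8}\|\bar f_i\|_p$. The total measure is at most $T$, so \eqref{e:sob} gives $\|\bar f_i\|_p\le\|f\|_p+CT^3L^{-i/2}\|\nabla f\|$. This proves \eqref{e:cs}.
\end{proof}

From now on, a family of retained cubes also stands for the part of $F_n$ that it covers. The maps $V^i$ of neighboring cubes agree on common faces, so together they define one Sobolev map. The next lemma is De Giorgi's iteration.

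\begin{lemma}\label{L:DG}
Let $\cA$ be a family of at most $n_0$ retained cubes of generation $j\leq n$. Let $\cA'$ be the family of retained cubes of generation $j$ that touch $\cA$, and suppose that $T_{n,R}\le T$ for $R\in\cA'$. Let $v$ be a bounded Sobolev function on $\cA'$ such that, at generation $j$,
\[
\int|\nabla v|^{p-2}\nabla v\cdot\nabla\varphi\le H\int\varphi
\]
for all bounded $\varphi\ge0$ in $W(F_n)$ that vanish outside $\cA'$. Then for every $\eta>0$,
\[
\sup_{\cA}v\le\eta\|\nabla v\|+C(\eta,T,n_0)\big(\|v_+\|_p+H^{1/(p-1)}\big),
\]
where the norms are taken over $\cA'$.
\end{lemma}

\begin{proof}
Let $\varrho$ be the distance, in the maximum norm, from the cubes of $\cA$. Choose $\varphi_k$ with values in $[0,1]$ and Lipschitz constant at most $2^{k+2}$, equal to $1$ where $\varrho\le\frac58 2^{-k}$ and to $0$ where $\varrho\ge\frac78 2^{-k}$. Put $\psi_k=\varphi_k(V^{i_k})$, where $i_k=8k+3$ for $k\ge1$ and $i_0\ge3$ is arbitrary. Then $\psi_k=1$ where $\varrho\le2^{-k-1}$, and $\psi_k=0$ where $\varrho\ge2^{-k}$. Put
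\[
f_k=\psi_k\,(v-1+2^{-k})_+,\qquad e_k=\|\nabla f_k\|^p+\|f_k\|_p^p .
\]
On the support of $\psi_{k+1}$, the function $w=(f_k-2^{-k-1})_+$ equals $(v-1+2^{-k-1})_+$. Testing with $\psi_{k+1}^pw$ gives
\begin{equation}\label{e:test}
e_{k+1}\le C\big(\|w\nabla\psi_{k+1}\|^p+\|w\|_p^p+H\|w\|_1\big).
\end{equation}
By \eqref{e:sob} with $i=0$,
\[
\|w\|_p^p+\|w\|_1\le C2^{kp_+}\|f_k\|_{p_+}^{p_+}\le C2^{kp_+}e_k^{1+a},\qquad a=p_+/p-1>0 .
\]
If $H\le1$, then \eqref{e:cs} and \eqref{e:test} yield
\[
e_{k+1}\le C_12^{-k}e_k+C_1^{k+1}e_k^{1+a},
\]
where $C_1>1$ does not depend on $i_0$. Put $A=C_1^{1/a}$. Choose $k_0$ with $C_12^{-k_0}\le1/(2A)$, and $\gamma>0$ with $C_1\gamma^a\le1/(2A)$. The bound $e_k\le\gamma A^{-k}$ then propagates from $k_0$ to all larger $k$. It holds at $k_0$ if $e_0$ is small enough. In that case $e_k\to0$, so $v\le1$ on $\cA$.

Applying this to a multiple of $v$ gives $\sup_\cA v\le C(e_0^{1/p}+H^{1/(p-1)})$ in general. Finally, testing with $\psi_0^pv_+$ bounds $e_0$ by the right side of \eqref{e:test} with $v_+$ and $\psi_0$ in place of $w$ and $\psi_{k+1}$. We conclude by \eqref{e:cs}, taking $i_0$ large.
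\end{proof}

For a cube $R$, let $kR$ be the concentric cube with $k$ times its side. A cube of generation $J\le n$ determines its chain of ancestors $R_0\supset R_1\supset\dots\supset R_J$. Call the scale $j<J$ \emph{good} for this chain if $T_{n,R}\le T_0$ for every cube $R\subset Q$ of generation $j+1$ that is contained in $5R_j$ but not in $5R_{j+1}$.

These families of cubes do not overlap for different $j$, so the corresponding events are independent. By \eqref{e:T}, we can fix $T_0$ so that each scale is bad with probability at most $(4L^d)^{-2}$, and so that $\P(T_{n,R}\le T_0)\ge1/2$. The probability that some chain of length $J$ has at least $J/2$ bad scales is then at most
\[
L^{dJ}\,2^J\,(4L^d)^{-J}=2^{-J}.
\]
Let $Z_n$ be the largest $J\le n$ for which there is such a chain. Then $\sup_n\E Z_n<\infty$.

\begin{lemma}\label{L:holder}
There is $\alpha>0$ with the following property. Suppose that $T_{n,Q}+Z_n\le T$. Let $u\in W(F_n)$ satisfy $|u|\le1$ and
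\begin{equation}\label{e:eq}
\Big|\tau^{-n}\int_{F_n}|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi\Big|\le H\int|\varphi|\,d\mu_n\qquad(\varphi\in W(F_n)),
\end{equation}
where $H>0$. Then $|u(x)-u(y)|\le C(T,H)\,(|x-y|\vee L^{-n})^\alpha$ for almost all $x,y\in F_n$.
\end{lemma}

\begin{proof}
Fix a chain of retained cubes, and let $o_j$ be the essential oscillation of $u$ on $F_n\cap5R_j$. We claim that, for good scales $j\ge j_0(T)$,
\begin{equation}\label{e:osc}
o_{j+1}\le(1-c)\,o_j+C(T,H)L^{-c'j},
\end{equation}
where $c,c'>0$ do not depend on $T$ or $H$. The lemma follows from this. Indeed, $o_j$ is non-increasing, and for $J>Z_n$ at least $J/4$ of the scales in $[J/4,J)$ are good, up to rounding.

Let $\cN$ be the family of retained cubes of generation $j$ that touch $R_j$. By (S3) it is connected through faces. We use three families of retained cubes of generation $j+1$.
\begin{itemize}
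\item $\cL$ consists of the children of $\cN$ that touch the boundary of their parent and are not contained in $7R_{j+1}$.
\item $\cA\subset\cL$ consists of the children of $\cN$ that touch $\partial(3R_j)$.
\item $\cA'$ consists of the cubes that touch $\cA$.
\end{itemize}
By (S1) every parent contains its whole boundary layer. Since $L\ge27$, this layer stays connected when the cubes in $7R_{j+1}$ are removed, and the layers of adjacent parents stay in contact. So $\cL$ is connected through faces, and by (S3) so is $\cL\cup\cA'$. Every cube of generation $j+1$ that touches $\cL\cup\cA'$ lies in $5R_j$ and not in $5R_{j+1}$. Hence all these cubes have $T_{n,R}\le T_0$.

Assume $o_j>0$. Let $m$ be the essential infimum of $u$ on $F_n\cap5R_j$, and put $\tilde u=(u-m)/o_j$. After replacing $u$ by $-u$ if necessary, $\tilde u\ge1/2$ on at least half of the measure of $\cL\cup\cA'$. Work at generation $j+1$. Since $\tau<\theta$, the function $\tilde u$ satisfies the rescaled form of \eqref{e:eq} with $\beta^{p-1}$ in place of $H$, where
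\[
\beta=(L^{-jp}H)^{1/(p-1)}/o_j .
\]
Put $v=-\log(\tilde u+\beta)$. Let $\varphi\ge0$ be bounded and vanish outside $5R_j$. Testing with $\varphi(\tilde u+\beta)^{1-p}$ gives
\begin{equation}\label{e:log}
(p-1)\int\varphi|\nabla v|^p+\int|\nabla v|^{p-2}\nabla v\cdot\nabla\varphi\le\int\varphi .
\end{equation}
Take $\varphi=\psi(V^0)^p$, where $\psi$ is a Lipschitz function equal to $1$ on the cubes of $\cL\cup\cA'$ and to $0$ on the cubes that do not touch them. We obtain $\|\nabla v\|\le C$ on $\cL\cup\cA'$. The function $(v-\log2)_+$ vanishes on half of the measure of this connected family. By \eqref{e:adj} and \eqref{e:sob}, its $L^p$ norm there is at most $C$. Lemma \ref{L:DG} and \eqref{e:log} now give $v\le C$ on $\cA$. In other words,
\[
u\ge m':=m+c\,o_j-(L^{-jp}H)^{1/(p-1)}\qquad\text{on }\cA .
\]

It remains to pass from $\cA$ to $\cN$. Work at generation $0$, and put $w=(m'-u)_+1_{\cN}$. This function belongs to $W(F_n)$, because $\cA$ covers all faces that $\cN$ shares with the rest of $F_n$. Moreover $\mu_n(\cN)\le3^dTL^{-j(d-1/16)}$. So for $j\ge j_0(T)$, \eqref{e:sob} shows that the functions $w_t=(w-t)_+$, $t\ge0$, satisfy $\|w_t\|_{p_+}\le C(T)\|\nabla w_t\|$. By \eqref{e:eq}, $\|\nabla w_t\|^p\le H\|w_t\|_1$. Combining these with H\"older's inequality gives
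\[
\|w_t\|_1\le C(T,H)\,\mu_n(w>t)^{1+p'/q}.
\]
The derivative of the left side in $t$ is $-\mu_n(w>t)$. Integrating this differential inequality gives $\sup w\le C(T,H)\mu_n(\cN)^{p'/q}$. Since $F_n\cap5R_{j+1}\subset\cN$, this proves \eqref{e:osc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:limit}]
\emph{Choice of the subsequence.} For $j\le n$ put
\[
X_{n,j}=\sum_RT_{n,R}^{6d},\qquad X'_{n,j}=\#\{R:T_{n,R}\le T_0\},
\]
where $R$ runs over the $W_jL^{jd_f}$ retained cubes of generation $j$. Given $F_j$, both are sums of independent variables with bounded variance. Put $O_j=[0,L^{-j}]^d$. The following variables have bounded expectations:
\begin{gather*}
T_{n,Q},\qquad Z_n,\qquad\sum_{1\le j\le n}j^{-p}T_{n,O_j}^p,\\
\sum_{j\le n}L^{-3jd_f/4}\Big(\big|X_{n,j}-\E[X_{n,j}|F_j]\big|+\big|X'_{n,j}-\E[X'_{n,j}|F_j]\big|\Big).
\end{gather*}
If $\sigma>1$ and $\mathbf S$ is almost surely coarse, fix $\gamma>0$ with $L^\gamma<\sigma^{1/p}$, and add to this list
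\begin{equation}\label{e:extra}
\max_{j\le n}\ \max_{R\text{ of generation }j}L^{-\gamma j}\Lambda\big(F^R,\tau^{(n-j)/p}\big).
\end{equation}
Its expectation is bounded because \eqref{e:main} then holds for all exponents.

By Fatou's lemma, almost surely there is a subsequence along which all these variables are bounded. Fix such a realization and subsequence; constants may now depend on them. For each retained cube $R$, the numbers $T_{n,R}$ are then bounded in $n$. Cubes of generation $j$ have $\mu_n$-measure at most $CL^{-j(d-1/16)}$, so $\mu$ charges neither points nor faces of cubes. By \cite[Theorem 8.5]{DM}, a further subsequence of $\cE_n$ $\Gamma$-converges to some $\cE$.

\smallskip
(i) Suppose that $\|f_n\|_{L^p(\mu_n)}+\cE_n(f_n)$ is bounded. By \eqref{e:sob}, $f_n$ is within $CL^{-i/2}$ of a step function of generation $i$, whose values are bounded in $n$. Hence $(f_n)$ is precompact in $L^p(K,\mu)$. This gives the compact embedding. The Poincar\'e inequality contained in \eqref{e:sob} passes to the limit, so $\cE$ vanishes only on constants. The other assertions hold for each $\cE_n$ and pass to the $\Gamma$-limit by taking recovery sequences. From Clarkson's inequalities and lower semicontinuity we get
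\begin{equation}\label{e:strong}
f_k\to f\text{ in }L^p\ \text{ and }\ \limsup_k\cE(f_k)\le\cE(f)<\infty\quad\Longrightarrow\quad\cE(f_k-f)\to0 .
\end{equation}

\smallskip
(ii) Suppose that $|f_n|\le1$ and that $\cE_n(f_n)$ is bounded. For $\beta>0$ let $u_{n,\beta}$ minimize
\[
\cE_n(u)+\beta\|u-f_n\|_{L^p(\mu_n)}^p .
\]
By truncation $|u_{n,\beta}|\le1$, so $u_{n,\beta}$ satisfies \eqref{e:eq} with $H=2^{p-1}\beta$. By Lemma \ref{L:holder}, along a subsequence $u_{n,\beta}$ converges uniformly to a H\"older continuous function $u_\beta\in\cW^p$.

Let $f\in\cW^p$ with $|f|\le1$, and take for $f_n$ a truncated recovery sequence. Then $\cE(u_\beta)+\beta\|u_\beta-f\|_{L^p(\mu)}^p\le\cE(f)$. By \eqref{e:strong}, $u_\beta\to f$ in $\cW^p$ as $\beta\to\infty$. Bounded functions are dense in $\cW^p$, again by \eqref{e:strong}. So $\cW^p\cap C(K)$ is dense in $\cW^p$.

Now let $x\ne y$ be points of $K$. Choose a Lipschitz function $\varphi:Q\to[0,1]$ that is $0$ near $x$ and $1$ near $y$, and put $f_n=\varphi(V^i)$ with $i$ large and fixed. Then $\cE_n(f_n)$ is bounded, $f_n=0$ near $x$, and $f_n=1$ near $y$. Hence $0\le u_{n,\beta}\le1$, $\cE_n(u_{n,\beta})\le C$ and $\|u_{n,\beta}-f_n\|_{L^p(\mu_n)}^p\le C/\beta$. Near $x$, the function $u_{n,\beta}$ satisfies the hypothesis of Lemma \ref{L:DG} with $H=0$. So does $1-u_{n,\beta}$ near $y$. Choosing first $\eta$ small and then $\beta$ large gives $u_\beta(x)<1/2<u_\beta(y)$. By (i), $\cW^p\cap C(K)$ is an algebra containing the constants. The Stone--Weierstrass theorem shows that it is dense in $C(K)$.

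\smallskip
(iii) For $\sigma\le1$ we follow the construction of \cite{CCK}. Compose a Lipschitz function with the map $V^1$ of $O_j$. This gives $\psi_j\in W(F_n)$ with values in $[0,1]$, equal to $1$ on $O_{j+1}$ and to $0$ outside $O_j$, such that $\cE_n(\psi_j)\le C\sigma^jT_{n,O_j}^p$. The gradients of the $\psi_j$ have disjoint supports. So the functions $\sum_{1\le j<n}\psi_j/j$ have bounded energy. They vanish outside $O_1$, so they are also bounded in $L^p(\mu_n)$. Any limit point belongs to $\cW^p$ and is at least $\sum_{i\le j}1/i$ on $O_{j+1}$. It is therefore unbounded.

Suppose that $\sigma>1$ and that \eqref{e:extra} is bounded. Let $f\in W(F_n)$ and $j<n$. By Lemma \ref{L:crude}, \eqref{e:adj} and (S3), both $|\bar f_{j+1}-\bar f_j|$ and the jumps of $\bar f_j$ between touching cubes are at most $C(L^\gamma\sigma^{-1/p})^j\cE_n(f)^{1/p}$. Apply this along a recovery sequence and use \eqref{e:sob}. It follows that every element of $\cW^p$ has a continuous version.

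\smallskip
(iv) Let $p=2$. By (i) and (ii), $\cE$ is a conservative, irreducible, regular Dirichlet form with discrete spectrum. To prove strong locality, it suffices to show that $\cE(f,f')=0$ when $f,f'\in\cW^2\cap C(K)$ have disjoint supports, because constants have zero energy.

Fix a generation $j$ at which the two supports are separated by several cubes. Let $\varphi$ be a Lipschitz function with values in $[0,1]$, equal to $1$ on the cubes that meet the support of $f$ and to $0$ on the cubes that do not touch these. Let $f_n$ be a recovery sequence for $f$, and put $\psi_n=\varphi(V^i)$, where $i$ is the depth below generation $j$. Then $\psi_nf_n\to f$. Also $f_n\to0$ in $L^2$ on the cubes where $\nabla\psi_n\ne0$. By \eqref{e:cs},
\[
\limsup_n\cE_n(\psi_nf_n)^{1/2}\le\cE(f)^{1/2}+CL^{-i/4}.
\]
Do the same for $f'$. The two modified sequences have disjoint supports. Letting $i\to\infty$, we get $\cE(f\pm f')\le\cE(f)+\cE(f')$. Hence $\cE(f,f')=0$.

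Finally, let $N_n(t)$ be the number of eigenvalues of $\cE_n$ on $L^2(\mu_n)$ that are at most $t$. Let $R$ be a retained cube of generation $j$. By \eqref{e:sob} and scaling, if $\bar f_i=0$ in $R$, then
\[
\int_Rf^2d\mu_n\le CT_{n,R}^6\,L^{-i}L^{-jd_w}\,\tau^{-n}\int_{F_n\cap R}|\nabla f|^2 .
\]
We can make $CT_{n,R}^6L^{-i}<1$ by imposing $L^{id}\le C'T_{n,R}^{6d}$ linear conditions in $R$. The min-max principle gives $N_n(L^{jd_w})\le C'X_{n,j}$.

In the other direction, suppose that $T_{n,R}\le T_0$. By (S1), $F^R$ contains the retained cube $[L^{-1}-L^{-2},L^{-1}]^d$, which does not touch $\partial Q$. Let $\varphi$ be a Lipschitz function equal to $1$ on this cube and to $0$ on $\partial Q$. Then $\varphi(V^2)$ defines a function supported in $R$ with Rayleigh quotient at most $CL^{jd_w}$. Hence $N_n(CL^{jd_w})\ge X'_{n,j}$.

We have $\E[X_{n,j}|F_j]\le CW_jL^{jd_f}$ and $\E[X'_{n,j}|F_j]\ge W_jL^{jd_f}/2$, and $W_j$ has a positive finite limit. By the choice of the subsequence, $X_{n,j}\le CL^{jd_f}$ and $X'_{n,j}\ge C^{-1}L^{jd_f}$ for all large $j$ and all $n\ge j$ in it. The eigenvalues of $\cE_n$ converge to those of $\cE$, by $\Gamma$-convergence and the compactness proved in (i); see \cite{KS}. This gives the asserted bounds on the eigenvalues and completes the proof.
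\end{proof}

\end{document}
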